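\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Convs}{Conventions}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Vassiliev classes for closed braids]{Configuration spaces and the completeness of Vassiliev classes for closed braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
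Rational Vassiliev invariants are shown to distinguish any two closed braids, that is, any two conjugacy classes in a braid group. For closed pure braids, the cohomology classes of finite order are complete in every degree. As a by-product, we prove that braid groups are conjugacy separable and that pure braid groups are conjugacy $p$-separable for every prime $p$. The main step is to reconstruct a pseudo-Anosov map from the linking numbers of its periodic points.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns Vassiliev's question \cite{V} of whether the classes of finite order on a space of knots are complete. We answer it affirmatively for closed braids, by means of fixed point theory in configuration spaces.

We state the results first, and then explain their background.

\subsection{Main results}

Let $B_n$ be the braid group and $P_n$ the pure braid group. A \emph{closed braid} is a free loop in the space of $n$-point subsets of the plane, so that deformation classes of closed braids are conjugacy classes in $B_n$. Let $J$ be the kernel of $\Q[B_n]\to\Q[S_n]$. It is generated by the crossing changes $\sigma_i-\sigma_i^{-1}$. A \emph{Vassiliev invariant of closed braids}, of order at most $k$, is a class function $B_n\to\Q$ whose linear extension vanishes on $J^{k+1}$.

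In subsection~\ref{finale} we prove:

\begin{Thm}\label{uno}
Two elements of $B_n$ on which all Vassiliev invariants of closed braids agree are conjugate in $B_n$.
\end{Thm}

There is a corresponding statement for labelled strands, Theorem~\ref{pure}. The two have the following consequences.

\begin{Cor}\label{kont}
The Kontsevich integral of a pure braid, taken modulo commutators in the algebra of horizontal chord diagrams, determines the conjugacy class of the braid in $P_n$.
\end{Cor}

\begin{Cor}\label{sep}
Non-conjugate elements of $B_n$ have non-conjugate images in some finite quotient. For every prime $p$, non-conjugate elements of $P_n$ have non-conjugate images in some quotient that is a finite $p$-group.
\end{Cor}

Let $C_n$ be the space of ordered configurations of $n$ points in the plane. Its free loop space $\mathcal LC_n$ is the space of closed pure braids. Vassiliev classes of any degree on this space are defined in Section~\ref{classes}, and in Section~\ref{higher} we prove:

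\begin{Thm}\label{due}
Every nonzero element of $H_*(\mathcal LC_n;\C)$ pairs nontrivially with some Vassiliev class.
\end{Thm}

\subsection{The setting}

Cattaneo, Cotta-Ramusino and Longoni \cite{CCL} used configuration space integrals to construct nontrivial Vassiliev classes on the space of imbeddings of $S^1$ into $\R^d$, $d>3$. In those dimensions Vassiliev's spectral sequence converges, and for long knots it collapses rationally \cite{LTV}. In dimension three completeness is open already in degree zero. No rational Vassiliev invariant is even known that distinguishes a knot from its inverse \cite{Ku}.

The classical positive result in dimension three is the theorem of Kohno \cite{Ko} and Bar-Natan \cite{BN} that Vassiliev invariants separate braids with fixed ends. It rests on the fact that $P_n$ is residually torsion-free nilpotent \cite{FR}. This says nothing about closed braids, since two elements that are not conjugate may become conjugate in every nilpotent quotient. Invariants of closed braids have been studied by Fiedler \cite{Fi}. Among related results in group theory, Paris \cite{Pa} proved that orientable surface groups are conjugacy $p$-separable. Liu \cite{Liu} proved that the action of a mapping class on the finite quotients of the surface group determines its conjugacy class up to finitely many possibilities. We know of no earlier proof of Theorem~\ref{uno} or of Corollary~\ref{sep}.

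The essential case is that of a pseudo-Anosov braid $\beta$, represented by a homeomorphism $f$. Each fixed point of $f$ can be added to $\beta$ as a new strand. Summing the resulting braids, weighted by fixed point index, defines an operator that pulls Vassiliev invariants back to Vassiliev invariants. We apply this operator to $\beta^M$ as many times as $f^M$ has fixed points. No cancellation is then possible, and we find that the Vassiliev invariants of $\beta$ determine the matrix of linking numbers of the fixed points of $f^M$. As $M\to\infty$, suitable alternating sums of four rows of this matrix converge to characteristic functions of rectangles. From these we recover the flat structure of $f$, and then $f$ itself.

Several ideas are borrowed. Twisted Lefschetz numbers were applied to the linking of periodic orbits by Matsuoka \cite{Ma}, and Liu \cite{Liu} used them to compare the periodic orbits of two mapping classes. Proposition~\ref{iterate} is a version of the trace formula of Jiang and Zheng \cite{JZ}, whose collapsible and peripheral terms correspond to our degenerate braids. The matrices in Lemma~\ref{Lfinite} are those of the Long--Moody construction \cite{Lo}. The use of four-term alternating sums is in the spirit of Otal's theorem on the marked length spectrum \cite{Ot}.

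We do not settle Vassiliev's question for knots in $\R^3$. Every knot is a closed braid, but the invariants used here need not be preserved by Markov stabilization.

\subsection{Plan of the paper}

Section~\ref{classes} contains the definitions, and Section~\ref{lefschetz} introduces the operator that adds a strand. In Section~\ref{linking} we match the periodic points of two braids that have the same invariants. In Section~\ref{reconstruction} we turn this matching into a homeomorphism.

In Section~\ref{complete} we determine the orientations, treat reducible and non-pure braids, and prove Theorem~\ref{uno} with its corollaries. Section~\ref{higher} deals with classes of higher degree. The Appendix collects the facts on pseudo-Anosov maps that are used along the way.

\begin{Convs}
We write $\Sigma=\C\cup\{\infty\}$. The \emph{marked points} of a braid in $P_n$ are its end-points $p_1,\dots,p_n$ together with $\infty$. The quotient of $P_n$ by its center, which is generated by the full twist $\Delta^2$, is the pure mapping class group of $\Sigma$ with these marked points. The terms pseudo-Anosov and reducible refer to this quotient.

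The linking number of the strands through $x$ and $z$ is written $\ell_x(z)$, and is set equal to zero if $x$ or $z$ is $\infty$. We write $[b]$ for the conjugacy class of $b$ in the pure braid group.
\end{Convs}

\section{Vassiliev classes on the space of closed braids}\label{classes}

Let $I$ denote the augmentation ideal of a group algebra. A function on a group is \emph{polynomial}, of order at most $k$, if its linear extension vanishes on $I^{k+1}$. Polynomial functions pull back under homomorphisms.

For a product of $N$ groups, $I^{k+1}$ is the sum of the spaces $I^{k_1}\otimes\dots\otimes I^{k_N}$ with $\sum k_j=k+1$. It follows that the polynomial functions on $P_n$ form an algebra, which we call $\Pol_n$. It also follows that if $v$ has order at most $k$, then so does
\begin{equation}\label{words}
b\mapsto v\bigl(c\,\alpha_1(b)\cdots\alpha_N(b)\bigr)
\end{equation}
for any $c\in P_n$ and any automorphisms $\alpha_j$ of $P_n$.

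Since $C_n$ is a $K(P_n,1)$, the cohomology of $\mathcal LC_n$ is the cohomology of $P_n$ with coefficients in the space of all functions on $P_n$, the action being by conjugation.

\begin{Def}
A \emph{Vassiliev class} on $\mathcal LC_n$ is a class in the image of $H^*(P_n;\Pol_n)$. We denote by $\V_n$ the algebra of Vassiliev classes of degree zero, that is, of polynomial class functions on $P_n$.

For pure braids, or linear combinations of their conjugacy classes, we write $\beta\approx\beta'$ if $v(\beta)=v(\beta')$ for all $v\in\V_n$.
\end{Def}

\begin{Lem}\label{basic}
\emph{(i)} If $\beta\approx\beta'$, then $\beta$ and $\beta'$ have the same linking numbers, $\beta^M\approx\beta'^M$ for all $M\ge1$, and the relation $\approx$ persists when the same strands are deleted from both.

\emph{(ii)} If $\sum a_i[b_i]\approx\sum a'_j[b'_j]$, then for every pure braid $b$ we have
\[
\sum_{b_i\approx b}a_i=\sum_{b'_j\approx b}a'_j.
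\]
\end{Lem}

\begin{proof}
Linking numbers and deletions of strands are homomorphisms, and powers are covered by \eqref{words}. This gives (i). For (ii), the unital algebra $\V_n$ separates the finitely many $\approx$-classes involved. Hence it contains a function equal to $1$ on the class of $b$ and to $0$ on the others.
\end{proof}

\section{The Lefschetz operator}\label{lefschetz}

\subsection{Adding a strand}

Let $S$ be the compact surface obtained from $\Sigma$ by replacing each marked point with a boundary circle. Represent $b\in P_n$ by an isotopy of the plane from the identity to a homeomorphism $g$ that extends to $S$. The trajectory of a fixed point $z$ of $g$ is a new strand, and defines a class $[b\cup z]$ in $P_{n+1}$. For $z\in\partial S$ the strand is pushed slightly into the interior. The class depends only on the Nielsen fixed point class of $z$. We set
\[
L(b)=\sum_z\ind(g,z)\,[b\cup z],
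\]
where $z$ runs over representatives of the fixed point classes of $g$ on $S$, and $\ind$ is the index of the class.

Let $F\subset P_{n+1}$ be the kernel of the deletion of the last strand, a free group on generators $x_1,\dots,x_n$. Let $s\colon P_n\to P_{n+1}$ be a homomorphic section of this deletion. The sum $L(b)$ is the image of the Reidemeister trace of $g$. By the Reidemeister trace formula \cite{FH,Ji} it is independent of the representative and equals
\begin{equation}\label{fox}
L(b)=[s(b)]-[\tr\mathcal M(s(b))],\qquad
\mathcal M(a)_{ij}=a\,\frac{\partial(a^{-1}x_ia)}{\partial x_j},
\end{equation}
where the derivatives are Fox derivatives.

\begin{Lem}\label{Lfinite}
If $v\in\V_{n+1}$, then $v\circ L\in\V_n$. Hence $\beta\approx\beta'$ implies $L^r(\beta)\approx L^r(\beta')$ for all $r$.
\end{Lem}

\begin{proof}
The kernel of $\Z[P_{n+1}]\to\Z[P_n]$ is a free left module on the $x_i-1$, and $\mathcal M(a)$ is the matrix of right multiplication by $a$. So $\mathcal M$ is multiplicative, and $v\circ L$ is a class function. Pure braids act trivially on $H_1(F)$, so the entries of $\mathcal M(a)-1$ lie in $I$. Therefore $\mathcal M\circ s$ takes $I^{k+1}$ to matrices with entries in $I^{k+1}$.
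\end{proof}

\subsection{Degenerate braids}

\begin{Def}
A pure braid is \emph{degenerate} if it has a representative that is the identity on a disc in $\Sigma$ containing exactly two marked points. Two marked points $x\ne y$ are \emph{twins} if $\ell_x-\ell_y$ is constant on the set of all other marked points.
\end{Def}

In a degenerate braid, the two points in the disc are twins. If $z\in\partial S$, then $b\cup z$ is degenerate: we can make $g$ the identity on a collar of the circle containing $z$, by an isotopy that keeps $z$ fixed.

Suppose that $b$ preserves a simple closed curve. We may take $g$ to be the identity near the curve, and then represent each fixed point class by a point off the curve. Thus every term of $L(b)$ preserves a curve that divides the old marked points in the same way. If $b$ is degenerate, we can shrink the disc and choose all the representatives outside it. So every term of $L(b)$ is degenerate as well.

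\begin{Prop}\label{iterate}
If $b$ is represented by a pseudo-Anosov map $g$, then
\[
L^r(b)=\sum_{(z_1,\dots,z_r)}\ \prod_{i=1}^r\ind(g,z_i)\ [b\cup z_1\cup\dots\cup z_r]+\text{degenerate terms},
\]
where the sum is over $r$-tuples of distinct unmarked fixed points of $g$.
\end{Prop}

\begin{proof}
The braid $b\cup z_1\cup\dots\cup z_r$ is represented by the same map $g$, with more marked points. Its fixed points are the remaining unmarked ones, whose indices are unchanged, and points on the boundary circles. The claim follows by induction from the remarks above.
\end{proof}

\section{Linking numbers of periodic points}\label{linking}

Let $\beta\in P_n$ be represented by a pseudo-Anosov map $f$ with dilatation $\lambda$, and by an isotopy $f_t$ of the plane from the identity to $f$. We extend the isotopy to all $t\in\R$ by $f_{t+1}=f_t\circ f$. We use the flat metric $d$ and the Markov partition into \emph{boxes} described in the Appendix. The set $\Fix(f^M)$ includes the marked points. For distinct finite points $x,z\in\Fix(f^M)$, the number $\ell_x(z)$ counts the turns made by $f_tz-f_tx$ for $0\le t\le M$.

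\subsection{Two ways of computing linking numbers}

Fix integers $s_1<\dots<s_K<s_{K+1}=s_1+M$. We write $\wind(c,z)$ for the winding number of a planar loop $c$ about $z$, which is zero for $z=\infty$.

\begin{Lem}\label{transport}
Let $x,y\in\Fix(f^M)$ be finite points. Let $\gamma_j$ be a path in $\C$ from $f^{s_j}y$ to $f^{s_j}x$, with $\gamma_{K+1}=\gamma_1$. If $z\in\Fix(f^M)$ and $f^{s_j}z\notin\gamma_j$ for all $j$, then
\[
\ell_x(z)-\ell_y(z)=\sum_{j=1}^K\wind\bigl(f^{s_{j+1}-s_j}\gamma_j-\gamma_{j+1},\ f^{s_{j+1}}z\bigr).
\]
\end{Lem}

\begin{proof}
Carry $\gamma_j$ along the isotopy from time $s_j$ to time $s_{j+1}$. The angle that it subtends at $f_tz$ changes by the rotation of $f_tx-f_tz$ minus the rotation of $f_ty-f_tz$. Now sum over $j$.
\end{proof}

For the second formula, let $x_1,\dots,x_m$ be distinct points of $\Fix(f^M)$, possibly including $\infty$. Let $a_1,\dots,a_m$ be nonzero integers with sum zero, and put $\Phi=\sum a_i\ell_{x_i}$. For each $j$ choose a box $E_j$ that contains no marked point and none of the points $f^{s_j}x_i$, and set $E_{K+1}=E_1$.

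Let $u_j$ be a path of length $s_{j+1}-s_j$ from $E_j$ to $E_{j+1}$ in the transition graph. Any choice of $u_1,\dots,u_K$ is the itinerary, from time $s_1$ on, of an unmarked point $z\in\Fix(f^M)$ different from all the $x_i$.

\begin{Lem}\label{separation}
There are integer-valued functions $\Phi_j$ with $\Phi(z)=\sum_j\Phi_j(u_j)$.

Let $C$ and $k\ge k_0$ be as in Lemma~\ref{mesh}. Suppose that, for some integer $t$ with $s_j+k\le t\le s_{j+1}-k$, the point $f^tx_1$ is at distance more than $C\lambda^{-k}$ from all the other $f^tx_i$. Then $\Phi_j$ is not constant.
\end{Lem}

\begin{proof}
Consider the continuous function
\[
\theta_t(w)=\frac1{2\pi}\sum_{x_i\ne\infty}a_i\arg(w-f_tx_i)\in\R/\Z
\]
on the complement of the points $f_tx_i$. Choose a real lift of $\theta_{s_j}$ on each $E_j$, using the same lift for $j=1$ and $j=K+1$. Consider a trajectory that is in $E_j$ at time $s_j$ and in $E_{j+1}$ at time $s_{j+1}$. Continue the first lift along it and subtract the second. The result is an integer that depends continuously on the trajectory. It is therefore constant on the cylinder of $u_j$, and we call it $\Phi_j(u_j)$. These integers add up to $\Phi(z)$.

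Now put $D^-=f^{t-s_j}(\operatorname{int}E_j)$ and $D^+=f^{t-s_{j+1}}(\operatorname{int}E_{j+1})$. Continuing the two lifts forward and backward in time gives real lifts of $\theta_t$ on $D^-$ and on $D^+$. On $D^-\cap D^+$ their difference takes the values of $\Phi_j$. If $\Phi_j$ were constant, then $\theta_t$ would have a real lift on $D^-\cup D^+$. But by Lemma~\ref{mesh} this set contains a Jordan curve separating $f^tx_1$ from the other $f^tx_i$, and $\theta_t$ has degree $\pm a_1\ne0$ on that curve.
\end{proof}

\subsection{Absence of twins}

\begin{Prop}\label{notwins}
For all large $M$, the braid formed by all points of $\Fix(f^M)$ has no twins.
\end{Prop}

\begin{proof}
Suppose that $x$ and $y$ are twins. Apply Lemma~\ref{separation} to $\ell_x-\ell_y$, with $K=1$ and $s_1=t-\lfloor M/2\rfloor$. We get
\[
d(f^tx,f^ty)\le\epsilon:=C\lambda^{-\lfloor M/2\rfloor}\qquad\text{for all }t\in\Z.
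\]
Fix small disjoint balls $U_p$ about the marked points $p$. The only orbit contained in $U_p$ is that of $p$, so for large $M$ neither $x$ nor $y$ is marked.

Choose paths $\gamma_t=\gamma_{t+M}$ from $f^ty$ to $f^tx$, of length at most $2\epsilon$ and avoiding the marked points. Call $t$ \emph{exceptional} if the loop $f\gamma_t-\gamma_{t+1}$ is essential in the complement of the marked points. Since $x$ and $y$ are not Nielsen equivalent, exceptional times exist.

At an exceptional time $t$, the point $f^tx$ is within $O(\epsilon)$ of a marked point $p$. As $f^{\pm1}$ are $\lambda$-Lipschitz, $f^{t'}x\in U_p$ whenever $|t'-t|\le M/2-c$, where $c$ is independent of $M$. In particular $p$ is the same for all exceptional times. Choose $t_0$ with $f^{t_0}x\notin U_p$. All exceptional times in $[t_0,t_0+M]$ are then within $c$ of the midpoint of this interval.

Let $t_1$ and $t_2$ be the first and the last of them. The loop
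\[
\eta=f^{t_2+1-t_1}\gamma_{t_1}-\gamma_{t_2+1}
\]
lies in $U_p\setminus\{p\}$. By Lemma~\ref{transport}, $\ell_x(q)-\ell_y(q)=\wind(\eta,q)$ for every marked point $q$. Since $x$ and $y$ are twins, this number does not depend on $q$, so $\eta$ is contractible in $U_p\setminus\{p\}$. Hence $f^M\gamma_{t_0}$ is homotopic to $\gamma_{t_0}$ in the complement of the marked points. This makes $f^{t_0}x$ and $f^{t_0}y$ Nielsen equivalent, a contradiction.
\end{proof}

\subsection{Matching the periodic points}

\begin{Thm}\label{matching}
Let $\beta$ be pseudo-Anosov and let $\beta'\approx\beta$. Then $\beta'$ is represented by a pseudo-Anosov map $f'$. For all large $M$ there is a bijection
\[
h_M\colon\Fix(f^M)\to\Fix(f'^M)
\]
that fixes the marked points and satisfies $\beta^M\cup X\approx\beta'^M\cup h_M(X)$ for every ordered set $X$ of unmarked fixed points. In particular $h_M$ preserves linking numbers.
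\end{Thm}

\begin{proof}
Let $z_1,\dots,z_r$ be all the unmarked fixed points of $f^M$, and put $b=\beta^M\cup z_1\cup\dots\cup z_r$. By Proposition~\ref{notwins}, no degenerate braid is $\approx$-equivalent to $b$. By Proposition~\ref{iterate}, the other terms of $L^r(\beta^M)$ come from orderings of the $z_i$, and they all have the same nonzero coefficient $\prod\ind(f^M,z_i)$. Lemmas~\ref{Lfinite} and~\ref{basic} now show that $L^r(\beta'^M)$ has a term $b'\approx b$.

Suppose that $\beta'$ is not pseudo-Anosov. It is then central or reducible, and it preserves a curve with two points $p_i,p_j$ on one side and two points $p_k,\infty$ on the other. So does $b'$. Each added strand lies on one of the two sides, and $b$ has the same linking numbers as $b'$. Hence, for all large $M$, every unmarked $z\in\Fix(f^M)$ satisfies
\begin{equation}\label{sides}
\ell_{p_i}(z)-\ell_{p_j}(z)=0\qquad\text{or}\qquad\ell_{p_k}(z)=\ell_{p_k}(p_i).
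\end{equation}
Take a box $E$ without marked points, and consider closed paths at $E$ of a fixed large length. By Lemma~\ref{separation}, neither $\ell_{p_i}-\ell_{p_j}$ nor $\ell_{p_k}-\ell_\infty$ is constant on them. So there are two such paths $u,v$ on which both functions differ. The functions are additive under concatenation, and so each takes three different values on $uu$, $uv$ and $vv$. One of these three points violates \eqref{sides}.

Thus $\beta'$ is pseudo-Anosov. Since $b'$ is not degenerate, it has the form $\beta'^M\cup z'_1\cup\dots\cup z'_r$ for distinct unmarked fixed points $z'_i$ of $f'^M$. Exchanging the roles of the two braids shows that these are all the unmarked fixed points. Set $h_M(z_i)=z'_i$, and delete strands to obtain the statement for a general $X$.
\end{proof}

\section{Reconstruction of a pseudo-Anosov map}\label{reconstruction}

In this section $M$ tends to infinity, possibly along a subsequence. A statement holds for \emph{most} $z$ if the proportion of $z\in\Fix(f^M)$ for which it holds tends to $1$.

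\subsection{Orbits that stay near a marked point}

Fix a finite marked point $o$ and a small ball $U$ about it. For an unmarked point $x\in\Fix(f^M)$, let $N(x)$ be the number of $t\in\Z/M$ with $f^tx\notin U$. Let $\osc(x)$ be the difference between the maximum and the minimum of $\ell_x-\ell_o$ on $\Fix(f^M)\setminus\{x,o\}$.

\begin{Lem}\label{oscillation}
There is a $k$, independent of $M$ and $x$, such that $\osc(x)\ge\lfloor N(x)/2k\rfloor$.
\end{Lem}

\begin{proof}
Take $k\ge k_0$ with $C\lambda^{-k}$ smaller than the radius of $U$. Among the times counted by $N(x)$ choose $K=\lfloor N(x)/2k\rfloor$ times $t_j$ with cyclic gaps at least $2k$. Apply Lemma~\ref{separation} with $s_j=t_j-k$. It expresses $\ell_x-\ell_o$ as a sum of $K$ non-constant integer-valued functions whose arguments can be chosen independently.
\end{proof}

A \emph{homoclinic point} is a point $w\neq o$ that lies on both a stable and an unstable separatrix of $o$. Let $u_w$ and $s_w$ be the unstable and the stable arc from $o$ to $w$, and set
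\[
\varphi_w(z)=\wind(u_w-s_w,z).
\]
This function is bounded, is locally constant off the two arcs, and vanishes near $\infty$. It satisfies $\varphi_{fw}\circ f=\varphi_w$.

\begin{Lem}\label{limit}
Let $x_M\in\Fix(f^M)$ be unmarked points with $N(x_M)$ bounded. Along a subsequence there are times $t^1_M,\dots,t^r_M\in\Z/M$, whose mutual distances tend to infinity, and homoclinic points $w_j=\lim f^{t^j_M}x_M$, such that
\[
\ell_{x_M}(z)-\ell_o(z)=\sum_{j=1}^r\varphi_{w_j}(f^{t^j_M}z)
\]
for most $z$, and for all marked $z\ne o$ once $M$ is large.
\end{Lem}

\begin{proof}
Along a subsequence, the times at which the orbit is outside $U$ fall into $r$ groups of length less than a fixed $T$, separated by gaps that tend to infinity. Choose $t^j_M$ in the $j$th group, and arrange that $f^{t^j_M}x_M$ converges to a point $w_j$. Then $w_j\neq o$ and $f^tw_j\in\overline U$ for $|t|\ge T$, so $w_j$ is homoclinic.

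Apply Lemma~\ref{transport} with $y=o$, using the radial segments from $o$ at the times $t^j_M\pm T$. The map $f$ takes radial segments in $U$ to radial segments, so the gaps contribute nothing. Move the loop contributed by the $j$th group to time $t^j_M$. It consists of two straight segments from $o$ to $f^{t^j_M}x_M$, which converge uniformly to $u_{w_j}$ and $s_{w_j}$.

The formula therefore holds for large $M$ whenever each $f^{t^j_M}z$ avoids a given neighborhood of $u_{w_j}\cup s_{w_j}$. These arcs have area zero and contain no marked point except $o$. Lemma~\ref{equi} completes the proof.
\end{proof}

\begin{Lem}\label{closing}
Suppose that $o$ has one prong. For each homoclinic point $w$ there are unmarked points $x_M(w)\in\Fix(f^M)$, defined for all large $M$, such that $\osc(x_M(w))$ is bounded and
\[
\ell_{x_M(w)}(z)-\ell_o(z)=\varphi_w(z)
\]
for most $z$ and for all marked $z\ne o$.
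\end{Lem}

\begin{proof}
Choose one of the two quadrants at $o$, with nonnegative coordinates in which $f(\xi,\eta)=(\lambda\xi,\eta/\lambda)$. For large $T$ we have $f^{-T}w=(a,0)$ and $f^Tw=(0,b)$ with $a,b>0$. Near $(a,0)$ the map $f^{2T}$ is
\[
(a+\xi,\eta)\mapsto(\kappa\lambda^{2T}\xi,\ b+\kappa'\lambda^{-2T}\eta),\qquad\kappa,\kappa'\in\{\pm1\}.
\]
The linear equations
\[
a+\xi=\kappa\lambda^M\xi,\qquad\eta=\lambda^{2T-M}(b+\kappa'\lambda^{-2T}\eta)
\]
have a solution with $\kappa\xi>0$ and $\eta>0$, which tends to zero as $M\to\infty$. It describes an orbit of period $M$ that follows $w$ for $2T$ steps and spends the remaining time in the quadrant. Let $x_M(w)=f^T(a+\xi,\eta)$.

The proof of Lemma~\ref{limit}, with $r=1$ and $t^1_M=0$, gives the formula. It also shows that $\ell_{x_M(w)}-\ell_o$ is, at all fixed points, the winding number of a loop made of two straight segments of bounded length. Here we perturb the loop slightly if it meets another fixed point. Such a loop crosses a shortest path to $\infty$ a bounded number of times, so its winding numbers are bounded.
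\end{proof}

\subsection{The limit of the bijections}

\begin{Thm}\label{rigid}
In the situation of Theorem~\ref{matching}, there is a homeomorphism $H$ of $\Sigma$ that fixes every marked point and satisfies $f'=Hf^{\pm1}H^{-1}$.
\end{Thm}

At this stage $H$ is allowed to reverse the orientation.

\begin{proof}
Primes will refer to $f'$, and marked points will be counted among the singular points. Choose a finite marked point $o$ at which $f$ has one prong, and let $\W$ be the countable set of its homoclinic points for $f$.

\emph{Step 1: the limiting identity.} Since $h_M$ is a bijection that preserves linking numbers, it preserves $\osc$. By Lemmas~\ref{closing} and~\ref{oscillation}, $N'(h_Mx_M(w))$ is bounded for each $w\in\W$.

Pass to a diagonal subsequence along which Lemma~\ref{limit} applies to all these sequences. We may also assume that any two of the resulting sequences of times either differ by a constant in $\Z/M$, or have distance tending to infinity. Choose a representative $t^\tau_M$ in each class $\tau$ of sequences differing by constants. We obtain
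\begin{equation}\label{star}
\varphi_w(z)=\sum_\tau\varphi'_{w^\tau}\bigl(f'^{\,t^\tau_M}h_Mz\bigr)
\end{equation}
for most $z$ and for all marked $z\ne o$. For each $w$ the sum is finite, and it has at most one homoclinic point $w^\tau$ of $f'$ for each $\tau$.

\emph{Step 2: polygons.} By a \emph{polygon} we mean a small closed disc $R$, not containing $o$, whose boundary consists of finitely many arcs of the two separatrices of $o$. The separatrices are dense, so every point other than $o$ has arbitrarily small polygonal neighborhoods. The corners of $R$ belong to $\W$. With alternating signs $a_w$ at the corners we have $\partial R=\sum a_w(u_w-s_w)$, and so
\[
\sum a_w\varphi_w=\one_R-\one_R(\infty).
\]
Put $\psi^\tau=\sum a_w\varphi'_{w^\tau}$. By \eqref{star} and Lemma~\ref{equi}, a sum of independent random variables distributed as the $\psi^\tau$ has the distribution of $\one_R-\one_R(\infty)$. A sum of two or more independent non-constant bounded variables takes at least three values. Hence exactly one $\psi^\tau$ is non-constant. The others are zero, because they vanish near $\infty$. For this $\tau=\tau(R)$ we can write
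\[
\psi^\tau+\one_R(\infty)=\one_{R'}
\]
off finitely many arcs of leaves through $o$. We take $R'$ to be open and equal to the interior of its closure.

If $\tau(R_1)\ne\tau(R_2)$, then by the same lemma $R_1$ and $R_2$ are independent events for the area measure, so they intersect. Any two small polygons are both disjoint from some third one. Thus $\tau(R)$ does not depend on $R$. After composing $h_M$ with $f'^{\,t^\tau_M}$ we have, for each polygon $R$,
\[
z\in R\iff h_Mz\in R'\qquad\text{for most }z.
\]
It follows that $R\mapsto R'$ preserves the area of every finite Boolean combination of polygons.

\emph{Step 3: rectangles go to rectangles.} Call a polygon $R$ \emph{good} if it is a rectangle without singular points, and if $\overline{R'}$ contains no singular point of $f'$. Polygons that are subrectangles of a good one are good.

If $\overline{R'}$ contains a singular point, then $R'$ contains the germ of a quadrant at that point. There are finitely many such germs, and the images of disjoint polygons cannot share one. So for each germ there is at most one point whose every neighborhood contains a polygon $R$ with that germ in $R'$. Consequently there is a finite set $Z\subset\Sigma$ such that all sufficiently small rectangular polygons near any point outside $Z$ are good.

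Let $R$ be good. The jump of $\psi^\tau$ across a leaf changes, along that leaf, only at the points $w^\tau$, and there by $\pm a_w$. Hence $R'$ has at most four corners, where a point at which two opposite quadrants meet counts twice.

Complete a component of $R'$ in its path metric. The result is a compact planar flat surface. By Gauss--Bonnet, the number of its convex corners minus the number of its reflex corners is four times its Euler characteristic. There are no closed leaves, so each boundary curve has at least two corners. Thus every component has at least four corners. We conclude that $R'$ is connected, and is a rectangle or an annulus.

The connected set $\Sigma\setminus(R\cup Z)$ is covered by the interiors of good rectangles $R_i$ disjoint from $R$. The sets $R_i'$ are connected, and overlap whenever the interiors of the $R_i$ do. Their union is therefore connected. It is disjoint from $R'$ and has full area in the complement of $R'$. If $R'$ were an annulus, that complement would have positive area on both sides of the core curve. So $R'$ is a rectangle.

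\emph{Step 4: the homeomorphism.} Cutting a good rectangle $R$ into two polygons gives a division of $R'$ into two rectangles, that is, a straight cut. A stable cut and an unstable cut produce four pieces of positive area, so their images have different directions. Hence all cuts in one direction go to cuts in one direction. Since inclusions and areas are preserved, the correspondence on the subrectangles of $R$ is induced by a unique area-preserving affine map $\operatorname{int}R\to R'$.

These maps fit together to form a map $H\colon\Sigma\setminus Z\to\Sigma$. It is injective, because disjoint rectangles have disjoint images. It takes the two foliations of $f$ to those of $f'$, possibly exchanging them, and its scale factors are locally constant, hence constant. So $H$ is Lipschitz and extends continuously to $\Sigma$.

The extension is onto, since its image is compact and has full area. It restricts to a homeomorphism between the complements of the finite sets $H^{-1}(H(Z))$ and $H(Z)$. These sets therefore have the same cardinality, and $H$ is a homeomorphism. For every polygon $R$ we have $R'=H(R)$ up to a set of area zero, as one sees by exhausting $R$ with good rectangles.

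\emph{Step 5: conclusion.} Let $p\ne o$ be marked, and let $R$ be a small polygon about $p$. Evaluating \eqref{star} at $z=p$ gives $p\in R'$. Letting $R$ shrink gives $H(p)=p$. The boundaries of the sets $R'$ lie on leaves through $o$, so the singular point $H(o)$ lies on such a leaf. No leaf joins two singular points, and so $H(o)=o$ as well.

The numbers of fixed points of $f^M$ and $f'^M$ agree, so $\lambda'=\lambda$ by Lemma~\ref{equi}. For one choice of the sign, $H^{-1}f'Hf^{\mp1}$ is thus an orientation-preserving isometry of the flat metric of $f$. It is a conformal automorphism of the sphere with at least three fixed points, so it is the identity.
\end{proof}

\section{Completeness in degree zero}\label{complete}

\subsection{Pseudo-Anosov braids}

We must exclude the three cases of Theorem~\ref{rigid} in which the orientation or the direction of time is reversed.

Normalize two of three points in the plane to $0$ and $1$. This identifies $P_3$ modulo its center with the free group $F_2=\pi_1(\C\setminus\{0,1\},\frac12)$ on the standard loops $a$ and $b$. Complex conjugation acts by the automorphism $W\mapsto\overline W$ that inverts $a$ and $b$. The element $W^{\mathrm{rev}}=\overline W^{-1}$ is the word $W$ read backward. For an unmarked $z\in\Fix(f^M)$, let $W(z)\in F_2$ represent the class of the braid formed by $p_1,p_2,z$.

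\begin{Lem}\label{chiral}
There are arbitrarily large $M$ and points $z\in\Fix(f^M)$ such that polynomial class functions on $F_2$ distinguish $W=W(z)$ from each of $W^{-1}$, $\overline W$ and $W^{\mathrm{rev}}$.
\end{Lem}

\begin{proof}
Take a box $E$ without marked points. A closed path at $E$ gives an element of $F_2$: follow a point of its cylinder, normalize the positions of $p_1$ and $p_2$, and close up inside $E$. This assignment is multiplicative, and it yields $W(z)$ for the corresponding periodic point $z$. The abelianization of $W(z)$ is
\[
\bigl(\ell_{p_1}(z)-\ell_{p_1}(p_2),\ \ell_{p_2}(z)-\ell_{p_1}(p_2)\bigr).
\]
By Lemma~\ref{separation}, no nonzero integral linear form in these coordinates is constant on the closed paths of a fixed large length. So two such paths give elements $u,v\in F_2$ with linearly independent abelianizations. Every nonempty positive word $W$ in $u$ and $v$ comes from a periodic point. Its abelianization is nonzero, which distinguishes it from $W^{-1}$ and $\overline W$.

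Consider the Magnus expansion $a\mapsto1+A$, $b\mapsto1+B$, followed by the projection to cyclic words. Its coefficients are polynomial class functions, and it commutes with reading words backward. Suppose that the image of every positive word in $u$ and $v$ were invariant under reversal. The same would hold for all elements of the algebra generated by $u-1$ and $v-1$. By the choice of $u$ and $v$, every monomial in $A$ and $B$ is the term of lowest degree of such an element. But the cyclic word $AABBAB$ differs from its reverse.
\end{proof}

\begin{Prop}\label{pA}
If $\beta$ is pseudo-Anosov and $\beta'\approx\beta$, then $\beta'$ is conjugate to $\beta$ in $P_n$.
\end{Prop}

\begin{proof}
Take $M$ and $z$ as in Lemma~\ref{chiral}. By Theorem~\ref{matching}, the pseudo-Anosov braids $\beta^M\cup z$ and $\beta'^M\cup h_M(z)$ are $\approx$-equivalent. Apply Theorem~\ref{rigid} to this pair, and delete all strands except the first two and the last. According to the orientation of $H$ and the sign of the exponent, $W(h_Mz)$ is conjugate to $W$, $W^{-1}$, $\overline W$ or $W^{\mathrm{rev}}$. Polynomial class functions agree on $W(h_Mz)$ and $W$, so only the first case can occur.

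Thus $H$ preserves the orientation and the exponent is $+1$. Hence $\beta'^M$ is conjugate to $\beta^M$ modulo the center. The two braids have the same linking numbers, so they are conjugate in $P_n$. Finally, roots are unique in $P_n$, because it is residually torsion-free nilpotent \cite{FR}.
\end{proof}

\subsection{Arbitrary pure braids}

\begin{Thm}\label{pure}
If $\beta,\beta'\in P_n$ and $\beta\approx\beta'$, then $\beta$ and $\beta'$ are conjugate in $P_n$.
\end{Thm}

\begin{proof}
We use induction on $n$, the cases $n\le2$ being clear. By Proposition~\ref{pA} we may assume that neither braid is pseudo-Anosov.

It suffices to find a set $A$ of finite marked points, with $2\le|A|\le n-1$, such that each braid preserves a curve enclosing exactly $A$. Indeed, after a conjugation the two curves coincide. Deleting strands identifies the stabilizer of this curve in $P_n$ with $P_{|A|}\times P_{n-|A|+1}$. By induction, the images of $\beta$ and $\beta'$ are conjugate in each factor.

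The canonical reduction system of a pure braid \cite[Chapter 13]{FM} determines a tree. Its leaves are the marked points, its inner edges are the curves, and its inner vertices are the complementary pieces. On each piece the braid is either pseudo-Anosov or the identity.

Call a set $D$ of strands pseudo-Anosov if the sub-braid on $D$ is pseudo-Anosov. For such a set, no inner edge has two points of $D\cup\{\infty\}$ on each side. So these points lie in distinct branches at a single vertex, which must be pseudo-Anosov. Conversely, at a pseudo-Anosov vertex choose one point from each branch that does not contain $\infty$. The resulting set is pseudo-Anosov, and such sets are precisely the maximal ones. If $D$ is one of them and $x\in D$, then the branch containing $x$ consists of those $y$ for which $(D\setminus\{x\})\cup\{y\}$ is again maximal pseudo-Anosov.

By Theorem~\ref{matching}, $\beta$ and $\beta'$ have the same pseudo-Anosov sets. So if one tree has a pseudo-Anosov vertex, then the other has a vertex whose branches contain the same marked points. Some branch contains at least two of them, and its curve provides $A$.

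There remains the case in which both braids are, modulo the center, products of nonzero powers of Dehn twists along the inner edges of their trees. Choose finite marked points $x,y$ attached to the same vertex of the tree of $\beta$. They are twins for $\beta$, and hence for $\beta'$. Suppose that the path from $x$ to $y$ in the tree of $\beta'$ contained an inner edge, with exponent $e\ne0$. Choose marked points $z,z'$ in side branches at the two ends of this edge. Then
\[
\ell_x(z)-\ell_y(z)-\ell_x(z')+\ell_y(z')=\pm e,
\]
which is impossible for twins. So $x$ and $y$ are attached to the same vertex in both trees, and we take $A=\{x,y\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{uno} and Corollaries~\ref{kont} and~\ref{sep}}\label{finale}

Suppose that all Vassiliev invariants of closed braids agree on $\beta,\beta'\in B_n$, and put $N=n!$. For $v\in\V_n$ define
\[
V(b)=\sum_{\sigma\in B_n/P_n}v(\sigma b^N\sigma^{-1}),\qquad b\in B_n.
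\]
This is a class function. On each coset of $P_n$ it is a sum of functions of the form \eqref{words}. Since $J^{k+1}=\Q[B_n]\,I^{k+1}$, where $I$ is the augmentation ideal of $P_n$, the function $V$ is a Vassiliev invariant of closed braids.

By Lemma~\ref{basic}(ii), $\beta'^N\approx\sigma\beta^N\sigma^{-1}$ for some $\sigma$. Theorem~\ref{pure} then shows that $\beta^N$ and $\beta'^N$ are conjugate. Two braids with the same $N$th power are conjugate, by a theorem of Gonz\'alez-Meneses \cite{GM}. This proves Theorem~\ref{uno}.

Let $\mathcal A$ be the complex graded algebra of horizontal chord diagrams on $n$ strands, completed with respect to the degree. The Kontsevich integral $\mathcal Z$ induces isomorphisms of algebras \cite{Ko}
\begin{equation}\label{kohno}
\C[P_n]/I^{k+1}\cong\mathcal A/\mathcal A_{>k}.
\end{equation}
So every element of $\V_n$ is the composition of $\mathcal Z$ with a linear form that vanishes on commutators. Corollary~\ref{kont} now follows from Theorem~\ref{pure}.

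For Corollary~\ref{sep}, let $v\in\V_n$, of order at most $k$, distinguish two given pure braids. The abelian group $\Z[P_n]/I^{k+1}$ is finitely generated, so we may take $v$ to be integer-valued. It still distinguishes the braids modulo $p^m$ for large $m$. Modulo $p^m$, it is a class function on the image of $P_n$ in the finite ring $(\Z/p^m)[P_n]/I^{k+1}$, and this image lies in the $p$-group $1+I$. The same argument, with $J$ in place of $I$, gives the finite quotients of $B_n$. \qed

\section{Completeness in every degree}\label{higher}

We now prove Theorem~\ref{due}, using complex coefficients throughout. The component of $\beta$ in $\mathcal LC_n$ is a classifying space for the centralizer $G_\beta$ of $\beta$ in $P_n$. A class is restricted to this component by restricting cochains to $G_\beta$ and evaluating their values at $\beta$.

Vassiliev classes form an algebra. By Theorem~\ref{pure}, those of degree zero take arbitrary values on any finite set of components. So it is enough to prove the following statement.

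\begin{Prop}
For every $\beta\in P_n$, the Vassiliev classes restrict onto $H^*(G_\beta)$.
\end{Prop}

\begin{proof}
We use induction on $n$. If $\beta$ is central, then $G_\beta=P_n$, and cochains with values in the constant functions suffice.

Suppose that the canonical reduction system of $\beta$ contains a curve. The group $G_\beta$ consists of pure braids, so it preserves that curve. Deleting strands identifies $G_\beta$ with the product of the centralizers of two smaller braids. Vassiliev classes pull back under these deletions, and the K\"unneth formula gives the claim.

Finally let $\beta$ be pseudo-Anosov. Its centralizer in the torsion-free group $P_n/\langle\Delta^2\rangle$ is infinite cyclic. So $G_\beta\cong\Z^2$, and $\Delta^2$ and $\beta$ span it rationally. A linking number gives a class of degree one that is nonzero on $\Delta^2$. We need one more, which vanishes on $\Delta^2$ but not on $\beta$.

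We have $P_n\cong P_n/\langle\Delta^2\rangle\times\Z$, and by Theorem~\ref{pure} the braid $\beta$ is not $\approx$-equivalent to a central one. Hence some polynomial class function on $P_n/\langle\Delta^2\rangle$ distinguishes $\beta$ from $1$. Recall that $\mathcal Z(\Delta^2)=\exp T$, where $T$ is the sum of all chords, a central element of $\mathcal A$. By \eqref{kohno} there is a linear form $\tau$ on $\mathcal A$, homogeneous of some degree $k>0$, that vanishes on commutators and on $T\mathcal A$ and satisfies $\tau(\mathcal Z(\beta))\ne0$.

Let $\delta$ be the derivation of $\mathcal A$ that multiplies each diagram by its degree. For $g\in P_n$ define a polynomial function $c(g)$ by
\[
c(g)(b)=\tau\bigl(\mathcal Z(b)\,\mathcal Z(g)^{-1}\,\delta\mathcal Z(g)\bigr).
\]
The Leibniz rule gives $c(gh)(b)=c(g)(hbh^{-1})+c(h)(b)$. So $c$ is a cocycle and defines a Vassiliev class of degree one. It satisfies
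\[
c(\Delta^2)(\beta)=\tau(\mathcal Z(\beta)T)=0,\qquad
c(\beta)(\beta)=k\,\tau(\mathcal Z(\beta))\ne0.\qedhere
\]
\end{proof}

\appendix
\section{Pseudo-Anosov maps of the marked sphere}

\subsection{Standard facts}

The following can be found in \cite{FLP,FM}. A pseudo-Anosov map $f$ of the marked sphere has a flat metric $d$ of area one, with finitely many cone points. In flat coordinates $f$ is affine. It stretches the unstable direction by $\lambda>1$ and contracts the stable one by $\lambda^{-1}$.

A point with $q$ prongs has cone angle $q\pi$. Points with one prong are marked, and by the Euler--Poincar\'e formula there are at least four of them. No leaf is closed, no leaf joins two singular or marked points, and every separatrix is dense. Near a marked point $p$, a point whose forward (backward) orbit stays near $p$ lies on a stable (unstable) separatrix of $p$.

An unmarked fixed point with $q\ge2$ prongs has index $1$ or $1-q$, which is never zero. Two distinct unmarked fixed points are never Nielsen equivalent in the complement of the marked points \cite{BK}.

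The map $f$ has a Markov partition with a primitive transition graph. We refine it so that its rectangles, the \emph{boxes}, are embedded, and so that for any two points some box avoids both of them and all marked points. A path of length $m$ from a box $E$ to a box $E'$ determines a subrectangle of $E$, its \emph{cylinder}, which $f^m$ maps into $E'$. These cylinders cover $\operatorname{int}E\cap f^{-m}(\operatorname{int}E')$.

Each closed path of length $M$ is the itinerary of a point of $\Fix(f^M)$. This correspondence is bijective apart from a bounded number of exceptions, which lie on the boundaries of the boxes. The coding takes the Parry measure of the graph to the area measure.

\subsection{Two estimates}

\begin{Lem}\label{equi}
We have $|\Fix(f^M)|\sim\lambda^M$. Let $t^1_M,\dots,t^r_M\in\Z/M$ have mutual distances tending to infinity, and let $z$ be uniformly distributed in $\Fix(f^M)$. Then the law of $(f^{t^1_M}z,\dots,f^{t^r_M}z)$ converges to the product of the area measures.
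\end{Lem}

\begin{proof}
Let $A$ be the transition matrix. By the Perron--Frobenius theorem, $\lambda^{-m}A^m$ converges to a projection of rank one. The number of closed paths of length $M$ is $\tr A^M\sim\lambda^M$. The number of those with prescribed subpaths of fixed length around the times $t^j_M$ is a product of $r$ entries of high powers of $A$. Their proportion therefore tends to the product of the Parry measures of the subpaths.
\end{proof}

\begin{Lem}\label{mesh}
There are constants $C$ and $k_0$ with the following property. Let $E,E'$ be boxes, let $m,m'\ge k\ge k_0$, and let $w\in\Sigma$. Then $f^m(\operatorname{int}E)\cup f^{-m'}(\operatorname{int}E')$ contains a Jordan curve that bounds a disc of diameter at most $C\lambda^{-k}$ with $w$ in its interior.
\end{Lem}

\begin{proof}
A long stable segment crosses some box, and by primitivity a long unstable segment crosses every box. So there is a $c$ such that any stable and any unstable segment of length at least $c$ meet. Applying powers of $f$, we see that they meet as soon as the product of their lengths is at least $\lambda c^2$.

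The set $f^m(\operatorname{int}E)$ contains an unstable segment whose length is at least a fixed multiple of $\lambda^k$. Its middle third meets every stable segment of length $\rho=C_1\lambda^{-k}$, for a suitable constant $C_1$. The same holds for $f^{-m'}(\operatorname{int}E')$ with the two directions exchanged.

Suppose first that $w$ is at distance at least $10\rho$ from the cone points. On each of the four half-leaves from $w$ choose such a crossing, at a distance between $\rho$ and $2\rho$ from $w$. The segments through these crossings bound a rectangle around $w$. Otherwise do the same on all separatrices of the nearby cone point, at distances between $20\rho$ and $21\rho$. For large $k$ this gives an embedded polygon around $w$ of diameter $O(\rho)$.
\end{proof}

\end{document}
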